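\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Id}{\mathrm{Id}}
\def\cO{\mathcal{O}}
\def\kc{\mathfrak{c}}
\def\km{\mathfrak{m}}
\def\kn{\mathfrak{n}}
\def\kp{\mathfrak{p}}
\def\wA{\widetilde{A}}
\def\A{\mathbb A}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}

\begin{document}

\title[On the Pythagoras numbers of local rings]{On the Pythagoras numbers of local rings and of principal ideal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pythagoras number of a ring is the least number of squares that suffices to write all its sums of squares. We determine which local rings of varieties over a real closed field or a number field have finite Pythagoras number, with no restriction on the singularities or on the residue field. We also construct a principal ideal domain with infinite Pythagoras number whose fraction field has Pythagoras number two, and we show that real affine surfaces whose curves at infinity are all real have infinite Pythagoras number.
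\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be a commutative ring. The \textit{length} of a sum of squares $f\in A$ is the least number of squares of elements of $A$ that add up to $f$. The supremum of these lengths is the \textit{Pythagoras number} $p(A)$ of $A$.

Pfister \cite{Pfister} proved that function fields of real varieties have finite Pythagoras number. Choi, Dai, Lam and Reznick \cite{CDLR} discovered that this finiteness may be lost when denominators are restricted. They showed that $p(\R[x,y])=\infty$, and that $p(A)=\infty$ if $A$ is a regular local ring of dimension $\geq 3$ with formally real residue field. This leads to the problem of deciding which local rings of varieties have finite Pythagoras number.

Much is known about it. Scheiderer \cite{Schlocal} proved that a two-dimensional regular local ring has finite Pythagoras number if its fraction field does. Fernando, Ruiz and Scheiderer \cite{FRS2} obtained bounds for singular two-dimensional local rings, provided they are excellent and Henselian. In the other direction, they showed in \cite{FRS1} that $p(A)=\infty$ for all excellent rings $A$ of \textit{real dimension} $\geq 3$, that is, whose real spectrum contains a specialization chain of length $3$.

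These results do not cover singular local rings of surfaces, which are not Henselian. Nor do they cover the local ring of a real threefold at a nonreal closed point, such as $\R[x,y,z]_{\langle x,y,z^2+1\rangle}$, whose real dimension is only $2$. Our first theorem solves the problem in all cases. A prime ideal is called \textit{real} if its residue field is formally real.

\begin{thm}[Theorem \ref{classif}]
\label{th1}
Let $A$ be a local ring of a variety over a real closed field or over a number field. The following are equivalent:
\begin{enumerate}[(i)]
\item The Pythagoras number of $A$ is finite.
\item One has $\dim(A/\kp)\leq 2$ for all real prime ideals $\kp\subset A$.
\end{enumerate}
\end{thm}

In particular, the real dimension does not govern the finiteness of $p(A)$, even for regular local rings. The implication (i)$\Rightarrow$(ii) follows from a more precise statement, valid over any field.

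\begin{thm}[Theorem \ref{infinite}]
\label{th2}
Let $A$ be a local ring of an integral variety over a field. If $\dim(A)\geq 3$ and $\Frac(A)$ is formally real, then $A$ contains sums of squares of every length $m\geq 1$.
\end{thm}

The lower bounds of \cite{CDLR} for local rings are read on the lowest order terms of a sum of squares. This cannot work at a nonreal point. Indeed, the completion of $\R[x,y,z]_{\langle x,y,z^2+1\rangle}$ contains $\sqrt{-1}$, so all its elements are sums of two squares, and the other localizations of this ring have finite Pythagoras number by \cite{Schlocal}.

We rely instead on a technique that Benoist \cite[Lemma 3.1 and \S 3.6]{Benoist} used to exhibit positive semidefinite elements that are not sums of squares. By means of a finite projection and of Bertini's theorem, one draws an irreducible subvariety through both the given point and a faraway real point. If a sum of squares vanishes on it, then so does each summand. We take this subvariety to be defined by the maximal minors $g_1,\dots,g_m$ of a matrix of size $(m-1)\times m$ whose entries vanish to high order at the point. The coefficients of all quadratic relations between the $g_i$ then vanish to high order as well, which prevents $g_1^2+\dots+g_m^2$ from being shortened.

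\vspace{1em}

By Theorem \ref{th2}, a regular ring may have infinite Pythagoras number although its fraction field does not. One may ask whether this can already happen for principal ideal domains. We believe that this question goes back to the problems closing \cite{CDLR}, and we know of no earlier answer. The analogous question for the level, that is, for the length of $-1$, is understood: the level of a principal ideal domain exceeds that of its fraction field by at most one, and this is sharp (see \cite{AB}). Pythagoras numbers behave very differently.

\begin{thm}[Theorem \ref{pid}]
\label{th3}
There exists a principal ideal domain $A$ containing $\Q$ such that $p(A)=\infty$ and $p(\Frac(A))=2$.
\end{thm}

The value $2$ is optimal: since $A$ is normal, $p(\Frac(A))=1$ would force $p(A)=1$. If one only requires $p(\Frac(A))$ to be finite, there is a very simple example (see Proposition \ref{easy}).

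\vspace{1em}

Our last result concerns coordinate rings of surfaces. The equality $p(\R[x,y])=\infty$ has been extended to certain double covers of the plane by B{\l}achut and Kowalczyk \cite{BK}, and to certain multiquadratic covers by Bychawski, G{\l}owacki and Kowalczyk \cite{BGK}. We give a criterion that does not refer to the shape of the equations.

\begin{thm}[Theorem \ref{surfaces} and Remark \ref{remsurf}]
\label{th4}
Let $X$ be an integral affine surface over a real closed field. Assume that the normalization of $X$ has a normal projective compactification in which every curve at infinity has Zariski-dense real points. Then $p(\cO(X))=\infty$.
\end{thm}

Unlike Theorem \ref{th1}, this is only a sufficient condition. We do not classify the affine surfaces with finite Pythagoras number.

\subsection*{Notation}

Varieties are separated and of finite type over a field, and need not be reduced or irreducible. A field is \textit{formally real} if $-1$ is not a sum of squares in it. Otherwise it is \textit{nonreal}, and its \textit{level} is the length of $-1$. A property holds for a \textit{general} element of a finite-dimensional vector space over an infinite field if it holds on a nonempty Zariski-open subset.

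\section{Generalities on real ideals and sums of squares}
\label{sec1}

We will freely use two standard facts (see \cite[Chapter 4]{BCR}). If an integral variety has a regular point with formally real residue field, then its function field is formally real. Conversely, if its function field is formally real, then its closed points with formally real residue field are Zariski-dense, by the Artin-Lang theorem. The next lemma is immediate from the definitions.

\begin{lem}
\label{real}
\begin{enumerate}[(i)]
\item A real prime ideal that contains $\sum_j h_j^2$ contains all the $h_j$.
\item If a valuation $v$ has formally real residue field, then $v(\sum_j h_j^2)=2\min_j v(h_j)$.
\end{enumerate}
\end{lem}

The following bound is classical.

\begin{lem}
\label{level}
Let $V$ be a discrete valuation ring with $2\in V^*$. If its residue field is nonreal, it has level at most $p(\Frac(V))$.
\end{lem}

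\begin{proof}
Choose $a_i\in V$ such that $f=1+\sum_i a_i^2$ has positive valuation. We may assume that $a_1$ is a unit. After adding a uniformizer to $a_1$ if necessary, $f$ has valuation $1$. Write $f=\sum_j b_j^2$ in $\Frac(V)$ with as few squares as possible, and with $b_1$ of minimal valuation. Then $f/b_1^2=1+\sum_{j\geq 2}(b_j/b_1)^2$ lies in $V$ and has odd valuation, so it vanishes in the residue field.
\end{proof}

Our upper bounds rest on the two theorems below.

\begin{thm}[{\cite{Schlocal}}]
\label{sch}
Let $R$ be a regular local ring of dimension two with $2\in R^*$. If $p(\Frac(R))$ is finite, then so is $p(R)$.
\end{thm}

\begin{thm}[{\cite{FRS2}}]
\label{frs}
Let $k$ be a formally real field whose nonreal finite extensions have level at most $\tau$. Every positive semidefinite quadratic form in $n$ variables over $k[t]$ is a sum of $2n\tau$ squares of linear forms over $k[t]$.
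\end{thm}

Finally, we state Bertini's theorem in the form that we need. It follows from the case $k=k'$ treated in \cite{Jouanolou}, because $\Lambda$ is Zariski-dense in $\Lambda\otimes_k k'$.

\begin{thm}[{\cite[Th\'eor\`emes 6.3 and 6.10]{Jouanolou}}]
\label{bertini}
Let $k\subset k'$ be a finite extension of fields of characteristic $0$, and let $Y$ be a geometrically irreducible variety over $k'$. Let $\Lambda$ be a finite-dimensional $k$-vector space of sections of a line bundle on $Y$, with no common zero. Assume that the image of the associated morphism has dimension $\geq 2$. Then the zero locus of a general element of $\Lambda$ is geometrically irreducible over $k'$, of dimension $\dim(Y)-1$.
\end{thm}

\section{Long sums of squares in local rings}
\label{sec2}

This section is devoted to Theorem \ref{th2}. We study the quadratic relations between maximal minors in \S\ref{relations}, we construct real determinantal ideals in \S\ref{determinantal}, and we combine the two in \S\ref{long}.

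\subsection{Quadratic relations between minors}
\label{relations}

The next lemma expresses the well-known fact that perfect prime ideals of height two are syzygetic. We include a proof.

\begin{lem}
\label{syz}
Let $S$ be a regular domain with $2\in S^*$, let $m\geq 2$, and let $M$ be a matrix of size $(m-1)\times m$ with entries in an ideal $\kc\subset S$. Assume that its signed maximal minors $g_1,\dots,g_m$ generate a prime ideal $I$ of height two. If $(a_{ij})$ is a symmetric matrix over $S$ such that $\sum_{i,j}a_{ij}g_ig_j=0$, then all the $a_{ij}$ belong to $\kc$.
\end{lem}

\begin{proof}
By the Hilbert-Burch theorem \cite[Theorem 20.15]{Eisenbud}, the matrix $M$ gives a resolution $0\to S^{m-1}\to S^m\to I\to 0$. Hence the symmetric algebra of $I$ is the quotient of $S[T_1,\dots,T_m]$ by the linear forms $L_i:=\sum_j M_{ij}T_j$. The degree $2$ part of the Koszul complex of the $L_i$ reads
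\begin{equation}
\label{koszul}
0\to {\textstyle\bigwedge^2}S^{m-1}\to S^{m-1}\otimes S^m\to\Sym^2(S^m)\to\Sym^2(I)\to 0.
\end{equation}
At a prime not containing $I$, the $L_i$ are part of a system of variables, so (\ref{koszul}) is split exact. As $I$ has height two, the Buchsbaum-Eisenbud criterion \cite[Theorem 20.9]{Eisenbud} shows that (\ref{koszul}) is exact.

By the Auslander-Buchsbaum formula, the associated primes of $\Sym^2(I)$ thus have height $\leq 2$. At a prime of height $\leq 2$, the ideal $I$ is either the unit ideal or the maximal ideal of a regular local ring, and in both cases $\Sym^2(I)$ coincides there with $I^2$. It follows that $\Sym^2(I)$ is torsion-free, hence that $\Sym^2(I)\to I^2$ is injective. So $\sum_{i,j}a_{ij}T_iT_j$ lies in the ideal generated by the $L_i$, and its coefficients belong to $\kc$.
\end{proof}

\subsection{Real determinantal ideals}
\label{determinantal}

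In \S\S\ref{determinantal}-\ref{long}, we fix a finitely generated domain $B$ of dimension $n\geq 3$ over a field $k$, such that $\Frac(B)$ is formally real. In particular, $k$ has characteristic $0$. Let $S=k[x_1,\dots,x_n]\subset B$ be a Noether normalization. Choose a free $S$-submodule $F\subset B$ and a nonzero $\delta\in S$ such that $\delta B\subset F$, and such that $B[1/\delta]$ is \'etale over $S[1/\delta]$.

\begin{prop}
\label{matrix}
Let $\kc\subset S$ be an ideal of height $\geq 3$ and fix $m\geq 2$. There exists a matrix $M$ of size $(m-1)\times m$ with entries in $\kc$ whose ideal $I$ of maximal minors has the following properties:
\begin{enumerate}[(i)]
\item The ideal $I\subset S$ is prime of height two, and $\delta\notin I$.
\item The ideal $IB[1/\delta]$ is a real prime ideal of $B[1/\delta]$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $X:=\Spec(B[1/\delta])$. The projection $\pi:X\to\A^n_k$ is \'etale, with image $\{\delta\neq 0\}$. Being smooth and connected, $X$ is a geometrically irreducible variety over some finite extension $k'$ of $k$. Choose a closed point $q\in X$ with formally real residue field such that $o:=\pi(q)$ is not in $V(\kc)$. Let $\km_o\subset S$ be the ideal of $o$. The set $Z:=V(\kc)\cup\{o\}$ has dimension $\leq n-3$. Let $U\subset\A^n_k$ be its complement.

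Let $W\subset\kc$ and $W'\subset\kc\cap\km_o$ be the subspaces of polynomials of degree $\leq e$. Take $e$ so large that the maps
\begin{equation}
\label{onto}
W\to S/\km_o\quad\textrm{and}\quad W'\to\km_o/\km_o^2
\end{equation}
are onto, and that $W'$ contains $c,cx_1,\dots,cx_n$ for all $c$ in a generating set of $\kc\cap\km_o$. If $\lambda_1,\dots,\lambda_{m-1}$ are homogeneous coordinates on $\P_k^{m-2}$, the linear system
$$\Lambda:=W'\lambda_1\oplus W\lambda_2\oplus\dots\oplus W\lambda_{m-1}$$
then defines an immersion of $U\times\P_k^{m-2}$ in a projective space. Choose successively $m$ general elements $\sum_i M_{ij}\lambda_i$ of $\Lambda$, for $1\leq j\leq m$. This defines the matrix $M$. As a set, $V(I)$ is the projection to $\A^n_k$ of the common zero locus of these $m$ sections.

We first show that $V(I)$ and $\pi^{-1}(V(I))$ are irreducible. The system $\Lambda$ defines a quasi-finite morphism on $\pi^{-1}(U)\times\P_k^{m-2}$, which has dimension $n+m-2$. Since $n\geq 3$, we may apply Theorem \ref{bertini} $m$ times. Consequently, $\pi^{-1}(U\cap V(I))$ is irreducible of dimension $\leq n-2$. As $\Lambda$ has no base point on $(U\cap V(\delta))\times\P_k^{m-2}$, which has dimension $\leq n+m-3$, our $m$ sections cut out in it a subset of dimension $\leq n-3$. So $V(I)\cap(Z\cup V(\delta))$ has dimension $\leq n-3$.

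On the other hand, all irreducible components of the determinantal scheme $V(I)$ have dimension $\geq n-2$ (see \cite[Exercise 10.9]{Eisenbud}). The same holds for $\pi^{-1}(V(I))$, because $\pi$ is \'etale. Hence $\pi^{-1}(U\cap V(I))$ is dense in $\pi^{-1}(V(I))$, and its image is dense in $V(I)$. Both schemes are thus irreducible of dimension $n-2$, and $\delta\notin I$.

We now look at the point $o$, where the first row of $M$ vanishes. Since the maps (\ref{onto}) are onto and $M$ is general, the other rows have rank $m-2$ at $o$, and the first row maps their two-dimensional common kernel injectively to $\km_o/\km_o^2$. Over $S_{\km_o}$, perform column operations that bring these other rows to the form $(0\ \,0\ \,\Id_{m-2})$. Then $IS_{\km_o}$ is generated by the first two entries of the first row, and they are independent in $\km_o/\km_o^2$. So $o$ is a regular point of $V(I)$.

The irreducible scheme $V(I)$ is therefore generically reduced. It is Cohen-Macaulay by the Hilbert-Burch theorem, hence reduced. This proves (i). The irreducible scheme $\pi^{-1}(V(I))$ is \'etale over $V(I)$, so it is reduced, and regular at $q$. As the residue field of $q$ is formally real, assertion (ii) follows.
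\end{proof}

\subsection{Sums of squares of prescribed length}
\label{long}

We may now prove Theorem \ref{th2}.

\begin{thm}
\label{infinite}
Let $\kp\subset B$ be a prime ideal of height $\geq 3$. For all $m\geq 1$, there exists a sum of squares of length exactly $m$ in $B_{\kp}$.
\end{thm}

\begin{proof}
We may assume that $m\geq 2$. Let $v$ be a discrete valuation of $\Frac(B)$ whose valuation ring dominates $B_{\kp}$. The prime ideal $\kn:=\kp\cap S$ has height $\geq 3$. Set $r:=3v(\delta)+1$ and apply Proposition \ref{matrix} to $\kc:=\kn^r$. Let $g_1,\dots,g_m$ be the signed maximal minors of the resulting matrix, and set $f:=\sum_{i=1}^m g_i^2$.

Suppose that $f$ is a sum of $l$ squares in $B_{\kp}$. Then $s^2f=\sum_{j=1}^l h_j^2$ for some $h_j\in B$ and $s\in B\setminus\kp$. By Proposition \ref{matrix} (ii) and Lemma \ref{real} (i), the $h_j$ belong to $IB[1/\delta]=IF[1/\delta]$. The coordinates of $\delta h_j$ in a basis of $F$ thus lie in $IS[1/\delta]\cap S$, which is equal to $I$ by Proposition \ref{matrix} (i). We may therefore write
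$$\delta h_j=\sum_{i=1}^m c_{ij}g_i,$$
for some matrix $C=(c_{ij})$ of size $m\times l$ over $B$.

The symmetric matrix $E:=CC^{\mathsf T}-(\delta s)^2\,\Id_m$ satisfies $\sum_{i,j}E_{ij}g_ig_j=0$. The entries of $\delta E$ lie in $F$. Applying Lemma \ref{syz} to each of the coordinates of $\delta E$ in a basis of $F$ shows that these entries lie in $\kn^rF$. Since $v(s)=0$, we get
$$v(E_{ij})\geq r-v(\delta)>2v(\delta s).$$
So $(\delta s)^{-2}CC^{\mathsf T}$ is congruent to $\Id_m$ modulo the maximal ideal of $v$. It follows that $C$ has rank $m$, hence that $l\geq m$.
\end{proof}

\section{Local rings with finite Pythagoras number}
\label{sec3}

In this section, $k$ is a field with the following property:
\begin{equation}
\label{hyp}
\textrm{all finitely generated field extensions of $k$ have finite Pythagoras number.}
\end{equation}
Real closed fields satisfy (\ref{hyp}) by \cite{Pfister}. So do number fields, as a consequence of the Milnor conjectures (see \cite{PfisterMilnor}).

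\subsection{Sums of squares of linear forms}

If a quadratic form over a ring $R$ is a sum of squares of linear forms, its \textit{length} is the least number of squares required. Let $g_n(R)$ be the supremum of these lengths, for forms in $n$ variables. As in \cite{CDLR} and \cite{FRS2}, we use this invariant to control finite $R$-algebras. The proof of the next proposition adapts to quadratic forms Scheiderer's strategy \cite{Schlocal} of working modulo a divisor with no real component.

\begin{prop}
\label{gn}
Assume that $k$ is formally real, and let $R$ be the localization of $k[x,y]$ at a maximal ideal. Then $g_n(R)$ is finite for all $n$.
\end{prop}

\begin{proof}
Let $K$, $\km$ and $\kappa$ be the fraction field, the maximal ideal and the residue field of $R$. Below, we call a form \textit{short} if it is a sum of squares of linear forms whose length is bounded in terms of $R$ and $n$ only. Since $p(R)$ is finite by (\ref{hyp}) and Theorem \ref{sch}, the product of a short form by a sum of squares of $R$ is short. Note also that any quadratic form in $X=(X_1,\dots,X_n)$ over a $\Q$-algebra is of the form $\sum_j X_jL_j$ with $L_j$ linear, hence may be written as
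\begin{equation}
\label{diff}
\sum_{j=1}^n\lambda_j^2-\sum_{j=1}^n\mu_j^2
\end{equation}
for some linear forms $\lambda_j$ and $\mu_j$.

Let $Q$ be the pull-back of the sum of $N$ squares by a linear map $G:R^n\to R^N$. We show in five steps that $Q$ is short.

\begin{Step}
\label{step1}
One may assume that the leading principal minors $\Delta_1,\dots,\Delta_n$ of $Q$ are nonzero and lie in no real prime ideal of height one.
\end{Step}

The module $R^N\cap K\cdot G(R^n)$ is reflexive of rank $\leq n$, hence free since $R$ is regular of dimension two. Replacing $R^n$ with it, we may assume that $G$ is injective with torsion-free cokernel. Then $G$ has rank $n$ over the residue field of any prime of height $\leq 1$. If this prime is real, $Q$ is anisotropic over its residue field, so no $\Delta_i$ vanishes there. This applies in particular to the zero ideal.

\begin{Step}
\label{step2}
There exists a nonzero $d\in R$, lying in no real prime of height one, with the following property. For every linear form $\mu$, there is a sum of squares $\sigma\in R$ such that $\sigma Q-(d\mu)^2$ is short.
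\end{Step}

Set $\Delta_0:=1$ and $q_i:=\Delta_{i-1}\Delta_i$. The Gram-Schmidt process yields an upper triangular matrix $P$ over $R$, with diagonal entries $\Delta_0,\dots,\Delta_{n-1}$, such that $Q(PX)=\sum_i q_iX_i^2$. The $q_i$ are values of $Q$, hence sums of squares in $R$. Set $c:=\det(P)$ and let $\ell_1,\dots,\ell_n$ be the entries of $cP^{-1}X$. They are linear forms over $R$, and $c^2Q=\sum_i q_i\ell_i^2$.

Define $d:=cq_1\cdots q_n$, which is a product of some $\Delta_i$. As $c\mu$ is an $R$-linear combination of the $\ell_i$, one has $d\mu=\sum_i a_iq_i\ell_i$ for some $a_i\in R$. With $\sigma:=c^2\sum_i q_ia_i^2$, Lagrange's identity gives
$$\sigma Q-(d\mu)^2=\sum_{i<j}q_iq_j(a_i\ell_j-a_j\ell_i)^2,$$
and the right-hand side is short.

\begin{Step}
\label{step3}
For all $r\geq 1$, the form $Q$ is congruent to a short form modulo $\km^r$.
\end{Step}

We may work in the completion $\kappa[[u,v]]$ of $R$. If $\kappa$ is nonreal, the claim follows from (\ref{diff}). Otherwise, we argue as in \cite{FRS2}. After truncating the entries of $G$ modulo $\km^r$, we may assume that they lie in $\kappa[u,v]$. A finite extension of $\kappa((u))$ is a Laurent series field over a finite extension $\kappa'$ of $\kappa$, and $\kappa'$ is a residue field of $\kappa[t]$. By Lemma \ref{level}, the nonreal finite extensions of $\kappa((u))$ thus have level at most $\tau:=p(\kappa(t))$, which is finite by (\ref{hyp}). Theorem \ref{frs} expresses $Q$ as a sum of $2n\tau$ squares of linear forms over $\kappa((u))[v]$. Their coefficients lie in $\kappa[[u]][v]$, by Lemma \ref{real} (ii) applied to the $u$-adic valuation.

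\begin{Step}
\label{step4}
The form $Q$ is congruent to a short form modulo $d^2$.
\end{Step}

We may assume that $d\in\km$. The total ring of fractions of $R/\langle d^2\rangle$ is a product of Artinian local rings with nonreal residue fields. By Lemma \ref{level} and Hensel's lemma, $-1$ is a sum of $p(K)$ squares in it. Hence there exists $e\in R$ prime to $d$ such that $-e^2$ is a sum of $p(K)$ squares modulo $d^2$. In view of (\ref{diff}), every quadratic form divisible by $e^2$ is congruent to a short form modulo $d^2$. Since $\langle d^2,e^2\rangle$ contains a power of $\km$, the claim follows from Step \ref{step3}.

\begin{Step}
The form $Q$ is short.
\end{Step}

By Step \ref{step4} and (\ref{diff}), there are linear forms $\mu_1,\dots,\mu_n$ such that $Q+T$ is short, where $T:=\sum_j(d\mu_j)^2$. By Step \ref{step2}, there is a sum of squares $\sigma\in R$ such that $\sigma Q-T$ is short. Hence both
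$$(1+\sigma)Q=(Q+T)+(\sigma Q-T)$$
and
$$(1+2\sigma)Q=(Q+T)+2(\sigma Q-T)+T$$
are short. As $R$ is local, one of $1+\sigma$ and $1+2\sigma$ is a unit. Its inverse is again a sum of squares, so $Q$ is short.
\end{proof}

\subsection{The classification}

Here is the general form of Theorem \ref{th1}.

\begin{thm}
\label{classif}
Let $A$ be a local ring of a variety over a field $k$ satisfying (\ref{hyp}). Then $p(A)$ is finite if and only if $\dim(A/\kp)\leq 2$ for all real prime ideals $\kp\subset A$.
\end{thm}

\begin{proof}
Passing to a quotient or to a localization does not increase the Pythagoras number. So the condition is necessary, by Theorem \ref{infinite} applied to $A/\kp$.

Assume that the condition holds. In characteristic $2$, one has $p(A)=1$. We may thus suppose that $2\in A^*$, so that all elements of $A$ are differences of two squares. If $A$ has no real prime ideal, then $-1$ is a sum of squares in $A$ by \cite[Theorem 4.3.7]{BCR}, and $p(A)$ is finite. From now on, we assume that $A$ has a real prime ideal. Then $k$ is formally real.

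Let $a_1,\dots,a_r$ generate the intersection of all real prime ideals of $A$. By the real Nullstellensatz \cite[Proposition 4.1.7]{BCR}, there exists $e\geq 1$ such that the $-a_i^{2e}$ are sums of squares. All the elements of $J:=\langle a_1^{2e},\dots,a_r^{2e}\rangle$ are then sums of squares of bounded length. It therefore suffices to prove that $p(A/J)$ is finite. The minimal primes of an intersection of real primes of a Noetherian ring are real \cite[Lemma 4.1.5]{BCR}, so $\dim(A/J)\leq 2$. Replacing $A$ with $A/J$, we may assume that $\dim(A)\leq 2$.

Lift to $A$ a transcendence basis of its residue field, and adjoin it to $k$. The new field $k\subset A$ is still formally real and still satisfies (\ref{hyp}). Now $A$ is the localization of a finitely generated $k$-subalgebra $B\subset A$ at a maximal ideal. This ideal contains all the minimal primes of $B$, so $\dim(B)\leq 2$. Choose a finite morphism $k[x,y]\to B$, not necessarily injective. Let $\kn\subset k[x,y]$ be the inverse image of the maximal ideal of $A$, and set $R:=k[x,y]_{\kn}$.

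The ring $B_{\kn}$ is generated as an $R$-module by finitely many elements $b_1,\dots,b_n$. Every sum of squares in $B_{\kn}$ is the value at $(b_1,\dots,b_n)$ of a sum of squares of linear forms over $R$. Since $A$ is a localization of $B_{\kn}$, we get $p(A)\leq p(B_{\kn})\leq g_n(R)$, and Proposition \ref{gn} concludes.
\end{proof}

\section{Principal ideal domains}
\label{sec4}

Here we use real prime ideals passing through nonreal points in another way: by inverting them, one removes these points without shortening any sum of squares.

\begin{lem}
\label{invert}
Let $\pi$ be a nonzero element of a domain $A$ that generates a real prime ideal. An element $f\in A$ that is a sum of $l$ squares in $A[1/\pi]$ is a sum of $l$ squares in $A$.
\end{lem}

\begin{proof}
Write $\pi^{2e}f=\sum_{j=1}^l h_j^2$ in $A$ with $e\geq 0$ minimal. If $e$ were positive, all the $h_j$ would be divisible by $\pi$ by Lemma \ref{real} (i), contradicting minimality.
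\end{proof}

\begin{prop}
\label{easy}
The ring $A$ obtained from $\R[x,y]$ by inverting all polynomials of degree one is a principal ideal domain, with $p(A)=\infty$ and $p(\Frac(A))\leq 4$.
\end{prop}

\begin{proof}
A maximal ideal of $\R[x,y]$ has codimension $\leq 2$ as a vector subspace, so it contains a polynomial of degree one. Hence $A$ is factorial of dimension $\leq 1$, that is, principal. Polynomials of degree one generate real prime ideals. So Lemma \ref{invert} gives $p(A)\geq p(\R[x,y])$, which is infinite by \cite{CDLR}. Finally, $p(\R(x,y))\leq 4$ by \cite{Pfister}.
\end{proof}

To lower the Pythagoras number of the fraction field to $2$, we use a tower of generic extensions, as is customary in the theory of quadratic forms. Let $\mathcal{F}$ be the class of countable factorial $\Q$-algebras with formally real fraction field. An inclusion $A\subset A'$ of rings in $\mathcal{F}$ is said to be \textit{good} if:
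\begin{enumerate}[(a)]
\item Every prime element of $A$ is prime or invertible in $A'$.
\item For all $l$, an element of $A$ that is a sum of $l$ squares in $A'$ is one in $A$.
\end{enumerate}
A composition of good extensions is good. The union of a sequence of good extensions is again in $\mathcal{F}$, and is good over each of its terms. Indeed, prime elements of each term are prime or invertible in the union, which is therefore factorial.

\begin{lem}
\label{bezout}
Every $A\in\mathcal{F}$ has a good extension that is a principal ideal domain.
\end{lem}

\begin{proof}
Let $a,b\in A$ be nonzero, and write $a=da'$ and $b=db'$ with $a'$ and $b'$ coprime. The element $\pi:=a'T+b'$ is prime in $A[T]$, and $A[T]/\langle\pi\rangle$ embeds in $\Frac(A)$. Set $A':=A[T,1/\pi]$. Using Lemma \ref{invert} and then setting $T=0$, we see that $A\subset A'$ is good. In $A'$, one has $\langle a,b\rangle=\langle d\rangle$.

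By countability, we may iterate this construction in such a way that every pair of nonzero elements of the union is treated at some stage. The union is then a factorial B\'ezout domain, hence a principal ideal domain.
\end{proof}

\begin{lem}
\label{conic}
Let $A\in\mathcal{F}$ be a principal ideal domain and let $g\in A$ be a sum of squares in $K:=\Frac(A)$. There is a good extension $A\subset A'$ such that $g$ is a sum of two squares in $\Frac(A')$.
\end{lem}

\begin{proof}
We may assume that $g$ is not a sum of two squares in $K$, and that it is squarefree. Write $g=g_1g_2$, where $g_1$ is the product of those prime factors of $g$ modulo which $-1$ is a square. By the Chinese remainder theorem, there exist $b,c\in A$ with $g_1c-b^2=1$. Consider the quadratic form
$$q:=g_1u^2+2buv+cv^2-g_2w^2.$$
It satisfies
\begin{equation}
\label{twosq}
g_1q=(g_1u+bv)^2+v^2-gw^2.
\end{equation}
As $q$ is primitive, and of rank $3$ over $K$, the ring $A':=A[u,v,w]/\langle q\rangle$ is a domain. By (\ref{twosq}), the element $g$ is a sum of two squares in $\Frac(A')$. Moreover, the cone $\{q=0\}$ has smooth points over a real closure of $K$, so $\Frac(A')$ is formally real. Setting $u=v=w=0$ defines a retraction $A'\to A$, which proves (b).

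Let $\pi\in A$ be prime. If $\pi$ does not divide $g_2$, then $q$ has rank $3$ modulo $\pi$. If it does, then $q$ reduces to a binary form of determinant $1$ over a field in which $-1$ is not a square. In both cases, $q$ is irreducible modulo $\pi$, so $\pi$ is prime in $A'$. This proves (a).

It remains to see that $A'$ is factorial. By Nagata's criterion (see \cite{Samuel}), it suffices to check this for $K[u,v,w]/\langle q\rangle$. This ring is normal, and its class group is the quotient of the Picard group of the conic $\{q=0\}$ by the hyperplane class. By (\ref{twosq}), the conic has no $K$-point, so this quotient is trivial.
\end{proof}

\begin{thm}
\label{pid}
There exists a principal ideal domain $A$ containing $\Q$ with $p(A)=\infty$ and $p(\Frac(A))=2$.
\end{thm}

\begin{proof}
Let $k$ be the field of real algebraic numbers. The ring $k[x,y]$ belongs to $\mathcal{F}$ and has infinite Pythagoras number (see \cite{CDLR}, or Theorem \ref{surfaces} below). Starting from it, apply Lemmas \ref{bezout} and \ref{conic} alternately. By countability, we may arrange that every sum of squares in the union $A$ of the resulting sequence is treated by Lemma \ref{conic} at some stage. Then $p(\Frac(A))\leq 2$.

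The ring $A$ is factorial and is an increasing union of principal ideal domains. So it is a factorial B\'ezout domain, hence principal. As it is good over $k[x,y]$, one has $p(A)=\infty$. Since $A$ is normal, this rules out $p(\Frac(A))=1$.
\end{proof}

\section{Surfaces that are real at infinity}
\label{sec5}

We conclude by proving Theorem \ref{th4}. The induction below is modelled on the one used in \cite{CDLR} for the affine plane. To carry it out on an arbitrary surface, we rigidify the summands by prescribing real zeros, an idea also found in Scheiderer's work on ternary forms \cite{Schlength}.

\begin{thm}
\label{surfaces}
Let $A$ be a finitely generated domain of dimension two over a real closed field $R$. Let $\mathcal{V}$ be a finite set of discrete valuations of $\Frac(A)$ that are trivial on $R$ and have formally real residue fields. Assume that the space
\begin{equation}
\label{filtr}
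\{a\in A\mid v(a)\geq -d\textrm{ for all }v\in\mathcal{V}\}
\end{equation}
is finite-dimensional for all $d\geq 0$. Then $A$ contains sums of squares of every length $m\geq 1$.
\end{thm}

\begin{proof}
We may discard the valuations that are nonnegative on $A$. The set $\mathcal{V}$ remains nonempty, so $\Frac(A)$ is formally real. The normalization $\wA$ of $A$ satisfies $c\wA\subset A$ for some $c\neq 0$. Hence the spaces (\ref{filtr}) remain finite-dimensional when $A$ is replaced with $\wA$.

Fix a smooth $R$-point $q$ of $\Spec(A)$ and finitely many generators of $A$. Let $\Delta\in A$ be a general polynomial of degree $\leq e$ in these generators among those vanishing at $q$, where $e\geq 1$. As each $v\in\mathcal{V}$ is negative on some generator, one has $v(\Delta)\leq -e$. The curve $\Spec(\wA/\Delta\wA)$ is irreducible, by Theorem \ref{bertini} applied to $\Spec(\wA)\setminus\{q\}$. It is smooth at $q$, and has no embedded point since $\wA$ is normal. So $\Delta\wA$ is a real prime ideal. We may thus choose successively $\Delta_1,\dots,\Delta_m\in A$ that generate distinct real prime ideals of $\wA$, and such that
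\begin{equation}
\label{growth}
v(\Delta_i)<v(\Delta_1\cdots\Delta_{i-1})\leq 0\quad\textrm{for all }v\in\mathcal{V}\textrm{ and }1\leq i\leq m.
\end{equation}

Let $W$ be the finite-dimensional space of those $a\in A$ with $v(a)\geq v(\Delta_1\cdots\Delta_m)$ for all $v\in\mathcal{V}$. For $0\leq i\leq m$, set $W_i:=W\cap\Delta_{i+1}\cdots\Delta_m\wA$. For $i\geq 1$, the quotient $W_i/W_{i-1}$ is a space of functions on the curve $C_i:=\Spec(\wA/\Delta_i\wA)$. It is nonzero, because $\Delta_{i+1}\cdots\Delta_m\in W_i\setminus W_{i-1}$. Since $C_i(R)$ is Zariski-dense in $C_i$, we can find a finite set $Z_i\subset C_i(R)$ and $g_i\in W_i\setminus W_{i-1}$ such that
\begin{equation}
\label{rigid}
\{h\in W_i\mid h\textrm{ vanishes on }Z_i\}=Rg_i\oplus W_{i-1}.
\end{equation}

Set $f_i:=g_1^2+\dots+g_i^2$. We claim that if $f_i=\sum_{j=1}^l h_j^2$ with $h_j\in W_i$, then $l\geq i$. This is clear for $i=0$, and we argue by induction on $i$. As $f_i$ vanishes on $Z_i$, so do the $h_j$. By (\ref{rigid}), one has $h_j=c_jg_i+w_j$ with $c_j\in R$ and $w_j\in W_{i-1}$. Restricting to $C_i$ shows that $\sum_j c_j^2=1$. After an orthogonal transformation of the $h_j$, we may assume that $(c_1,\dots,c_l)=(1,0,\dots,0)$. Then
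\begin{equation}
\label{descent}
f_{i-1}=2g_iw_1+\sum_{j=1}^l w_j^2.
\end{equation}
It follows that $\Delta_i^2$ divides $g_iw_1$ in $\wA$, hence that $w_1=\Delta_i^2\Delta_{i+1}\cdots\Delta_m w$ for some $w\in\wA$. Since $w_1\in W$, we deduce from (\ref{growth}) that $v(w)>0$ for all $v\in\mathcal{V}$. The powers of $w$ thus span a finite-dimensional space, so $w$ is algebraic over $R$. Having positive valuation, it is zero. Now (\ref{descent}) expresses $f_{i-1}$ as a sum of $l-1$ squares of elements of $W_{i-1}$, and the claim follows by induction.

In any expression $f_m=\sum_j h_j^2$ in $A$, the $h_j$ belong to $W=W_m$ by Lemma \ref{real} (ii). Hence $f_m$ has length $m$.
\end{proof}

\begin{rem}
\label{remsurf}
To deduce Theorem \ref{th4}, let $\mathcal{V}$ be the set of valuations associated with the curves at infinity. The space (\ref{filtr}) then consists of sections of a coherent sheaf on the compactification, so it is finite-dimensional.
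\end{rem}

\end{document}
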